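\documentclass{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{axiom}[theorem]{Axiom}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\sO}{\mathscr O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\DD}{\mathbb D}
\newcommand{\Bt}{\widetilde{\mathbf B}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
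\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{The Robba condition and limits of crystalline representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which $p$-adic representations of $G_{\Qp}$ can be approximated by crystalline ones when the dimension is bounded and the weights are not. A direct summand of a limit of crystalline representations satisfies the Robba condition for the connection on its $(\varphi,\tau)$-module. We prove the converse in every dimension and for every prime, under a Diophantine condition on the exponents. The main ingredient is a closing theorem for matrix cocycles over $\Zp$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $G=G_{\Qp}$. Representations have coefficients in a finite extension $E/\Qp$, which we enlarge freely. A representation is a \emph{limit of crystalline representations} if it is a uniform limit of crystalline homomorphisms $G\to\GL_N(\overline{\mathbb Q}_p)$.

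If the Hodge--Tate weights stay bounded, such a limit is crystalline. This was conjectured by Fontaine and proved by Berger and T.~Liu \cite{Ber04,Liu07}. At the other extreme, Gao--Liu \cite{GL20} show that every torsion representation is a quotient of a crystalline lattice, if both the weights and the rank may grow. This paper concerns the intermediate problem: \emph{bounded rank and arbitrary weights}. Crystalline points are Zariski dense in deformation spaces \cite{Che13,BIP23}, but this does not describe their $p$-adic closure.

Our answer uses the operator $N_\nabla$ on $(\varphi,\tau)$-modules over the Robba ring. It goes back to Kisin \cite{Kis06}, is defined for all representations in \cite{Gao23}, and is related to Galois cohomology by Gao--Zhao \cite{GZ}. We show that its radius of convergence governs approximation by crystalline representations.

\subsection{Robba representations}

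\begin{notation}
Let $U$ be the annulus $p^{-p}<|u|<p^{-1/p}$ over $E$. Put $x=u/p$ and $\theta=x\,d/dx$. Let $U_0$ and $U_1$ be the parts of $U$ where $|x|<1$ and $|x|>1$. The map $\varphi:u\mapsto u^p$ sends $U_1$ onto $U_0$.
\end{notation}

\begin{defn}
A \emph{Robba module} is a finite free $\cO(U)$-module $D$, with a connection $\theta$ having at most a simple pole at $x=1$, and a horizontal isomorphism $\varphi^*(D|_{U_0})\simeq D|_{U_1}$. We require the \emph{Robba condition}: at the generic point of each circle $|x|=\rho$, the horizontal sections converge on the open disc of radius $\rho$.
\end{defn}

Taylor's formula turns $D$ into a $(\varphi,\tau)$-module on which $N_\nabla$ is a multiple of $\theta$, cf.\ Construction \ref{cons}. When it is \'etale we obtain a representation $V(D)$, which we call a \emph{Robba representation}.

\begin{defn}
Call $\lambda\in\Zp$ \emph{Diophantine} if $|m+\lambda|\ge c(1+|m|_\infty)^{-c'}$ for some $c,c'>0$ and all $m\in\Z$. Let $D$ be a Robba module of rank $d$. Let $a_1,\dots,a_d\in\Zp$ be its Christol--Mebkhout exponents on $U_0$. Let $s_1,\dots,s_d\in\Zp$ be its exponents at $x=1$; up to sign, these are the Sen weights. We call $D$ and $V(D)$ \emph{generic} if the $3d+1$ numbers $0,a_i,pa_i,s_i$ have pairwise Diophantine differences.
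\end{defn}

Almost every element of $\Zp$ is Diophantine, and so is every algebraic element outside $\Z$.

\begin{theorem}[cf.\ Thms.\ \ref{necessary} and \ref{sufficient}]\label{main}
Let $p$ be any prime, and let $V$ be a representation of $G$ of any dimension.
\begin{enumerate}
\item If $V$ is a direct summand of a limit of crystalline representations, then $V$ is Robba.
\item If $V$ is Robba and generic, then there is a representation $V'$ such that $V\oplus V'$ is a limit of crystalline representations, all defined over one finite extension of $E$.
\end{enumerate}
\end{theorem}

\begin{cor}
Let $T$ be a lattice in a generic Robba representation. There is an integer $N$ such that, for every $n$, the module $T/p^n$ is a direct summand of the reduction modulo $p^n$ of a crystalline lattice of rank $N$.
\end{cor}

Thus the loose lifts of \cite{GL20} can be chosen of bounded rank for these representations.

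\subsection{A closing theorem}
A generic Robba module extends to a Fuchsian system with singularities at $0,1,\infty$. Such a system has $(d-1)(d-2)$ accessory parameters, so for $d\geq3$ it is not determined by its exponents. Crystalline representations correspond to systems with trivial monodromy.

\begin{proof}[Sketch of main ideas]
The Mellin transform of the system is a recurrence $v(j+1)=R(j)v(j)$. We regard it as a cocycle over translation by $1$ on $\Zp$. The Robba condition implies that its first return cocycles to the discs $p^n\Zp$ form a compact family.

We multiply $R$ by a rational matrix of bounded degree with zeros and poles in $p^n\Zp$, chosen so that the recurrence becomes diagonal. The factor must be very flat at infinity, since otherwise logarithmic growth of the solutions would amplify its effect on the other discs. On the differential side, we have added a trivial system and perturbed the sum slightly so that it becomes triangular. A second perturbation makes the monodromy trivial. Finally, further summands allow us to restore the Frobenius.
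\end{proof}

\begin{remark}
We record where the tools come from. The Galois action by Taylor's formula is the one in the theory of Breuil and Kisin. The algebraic Mellin transform is that of Loeser--Sabbah \cite{LS91}. Passing from a difference equation to a connection is the confluence of Andr\'e--Di Vizio and Pulita \cite{ADV04,Pul08}. Lemma \ref{reduce} combines Dwork's construction of exponents with the idea of almost reducibility from KAM theory. The choice of levels in Lemma \ref{levels} is modelled on Pliss times in dynamics.
\end{remark}

\subsection{Structure of the paper}
In \S\ref{s2} we collect facts on differential modules. In \S\ref{s3} we relate Robba modules to representations and prove Thm.\ \ref{main}(1). In \S\ref{s4} we prove the closing theorem from an axiom, which is verified in \S\ref{s5}. Thm.\ \ref{main}(2) is proved in \S\ref{s6}.

\section{Notations: differential modules and normal forms}\label{s2}

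\begin{notation}
A \emph{system} $\cA$ is the equation $\theta y=\cA y$. A gauge $W$ changes it to $W^{-1}\cA W-W^{-1}\theta W$. The gauge is \emph{normal} if the result is a constant matrix. For constant matrices $A,B$ we put
\[ [A,B]=(A-xB)/(1-x). \]
Its exponents at $0,\infty,1$ are the eigenvalues of $A$, $B$, $B-A$. Convergence on an open annulus means locally uniform convergence.
\end{notation}

We use four classical results about a module of rank $d$ satisfying the Robba condition; see \cite[Ch.\ 13 and 18]{Ked10}.
\begin{itemize}
\item[(F1)] (Dwork--Robba.) On each circle, $\|\binom{\theta}{m}\|\le c(1+m)^{d-1}$. Here $c$ depends only on $p$, $d$ and a bound for the connection matrix. In particular the Robba condition passes to limits.
\item[(F2)] (Dwork.) On a closed annulus, for each $k$ there are integers $t_a$ and sections $e_a$ in the image of $1_{t_a+p^k\Zp}(\theta)$, $1\le a\le d$, whose matrix has norm $p^{O(k)}$ and has determinant of norm $\ge1$ on every circle.
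\item[(F3)] (Christol--Mebkhout.) On an open annulus, if the exponents $a_i$ have Diophantine differences, there is a normal gauge with constant matrix $\diag(a_i)$.
\item[(F4)] (Christol.) Suppose the module lives on a disc with one logarithmic pole, whose exponents have Diophantine differences. If the Robba condition holds at the boundary, the formal solutions at the pole converge on the open disc.
\end{itemize}
In (F2), $h(\theta)$ is defined by the Mahler expansion of $h$. If $h$ is analytic and bounded by $1$ on each disc of radius $p^{-k}$ centred in $\Zp$, then $\|h(\theta)\|\le p^{O(k)}$, by (F1) and Amice's theorem.

\begin{lemma}\label{dio}
Let each of $\lambda,\lambda'$ be zero or Diophantine. Let $\lambda_n=\lambda'+N_n$ with $N_n\in\Z$, $|N_n|_\infty=O(p^n)$ and $|\lambda_n-\lambda|=O(p^{-n})$. For integers $m\ne0$ with $m+\lambda_n\neq0$, the number $|m+\lambda_n|^{-1}$ is bounded by a polynomial in $|m|_\infty$ independent of $n$.
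\end{lemma}
\begin{proof}
If $|m+\lambda|>|\lambda_n-\lambda|$, use the bound for $\lambda$. Otherwise $p^n$ is bounded by a polynomial in $|m|_\infty$, and we use the bound for $\lambda'$.
\end{proof}

\begin{lemma}\label{nf}
\begin{enumerate}
\item Let $\cA_n\to\cA$ be analytic on $|x|<1$, and let $W=1+O(x)$ be a normal gauge for $\cA$ on this disc. Suppose $(m-\ad\cA_n(0))^{-1}$ is bounded by a polynomial in $m\ge1$ independent of $n$. Then on any smaller disc there are normal gauges $W_n=1+O(x)$ for $\cA_n$, $n\gg0$, with $W_n\to W$.
\item Let $\cA_k\to\cA$ be upper triangular systems on an open annulus with constant diagonals $(\lambda_{l,k})_l$ and $(\lambda_l)_l$. Suppose that the $\lambda_{l,k}$ are integers of size $O(p^k)$, that $|\lambda_{l,k}-\lambda_l|=O(p^{-k})$, and that each $\cA_k$ has a full set of analytic solutions. Let $W$ be a normal gauge for $\cA$ whose constant matrix has eigenvalues $\lambda_l+n_l$, $n_l\in\Z$, with differences zero or Diophantine. Then there are normal gauges $W_k\to W$ whose constant matrices have eigenvalues $\lambda_{l,k}+n_l$.
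\end{enumerate}
\end{lemma}
\begin{proof}
(1) Fix $\rho<1$ and a large $m_0$. The formal gauges converge coefficientwise to $W$. Their truncations at order $m_0$ therefore reduce us, for $n\gg0$, to $\cA_n(0)+F$ with $F=O(x^{m_0})$ and $|F|_\rho\le1$.

Suppose $F=O(x^m)$ has norm at most $1$. A gauge $1+Y$, with $Y$ in degrees $m,\dots,2m-1$ and $|Y|\le m^c$, makes the remainder $O(x^{2m})$. After multiplying the radius by $m^{-2c/m}$, we have $|Y|\le m^{-c}$, and the new remainder has norm at most $1$. Iterate with $m=2^im_0$. As $m_0\to\infty$, both the total loss of radius and the total correction tend to $1$.

(2) After the gauge $\diag(x^{-n_l})$ we may assume $n_l=0$. Remove the nonconstant Laurent terms one superdiagonal at a time. For the term $x^m$ in entry $(l,l')$ we divide by $m-\lambda_{l,k}+\lambda_{l',k}$. If this number is zero, so is the coefficient, since otherwise the subquotient with indices $l,\dots,l'$ would have a logarithmic solution. By Lemma \ref{dio}, the resulting gauges converge to a normal gauge for $\cA$. It differs from $W$ by a constant matrix, because no two eigenvalues differ by a nonzero integer.
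\end{proof}

\section{Robba modules and Galois representations}\label{s3}

We use the period rings $\Bt^I$ of \cite{GZ}, with $K_\infty=\Qp(p^{1/p^\infty})$ and $u=[p^\flat]$. Thus $g(u)=[\varepsilon]^{c(g)}u$ for the Kummer cocycle $c$, and $t=\log[\varepsilon]$.

\begin{construction}\label{cons}
Let $D$ be a Robba module. Let $I$ correspond to a closed subannulus of $U$ whose boundary avoids $|x|=1$. Define a semilinear action of $G$ on $D\otimes\Bt^I$ by
\begin{equation}\label{taylor}
g(v)=\sum_{m\ge0}([\varepsilon]^{c(g)}-1)^m\tbinom{\theta}{m}v\qquad(v\in D).
\end{equation}
The terms have no pole, since $u-p$ divides $[\varepsilon]-1$. The series converges by (F1) on the two boundary circles. The action commutes with Frobenius, the elements of $D$ are locally analytic, and $\nabla_\tau=t\theta$.

Frobenius extends $D$ to $p^{-p}<|u|<1$. We obtain a $(\varphi,\tau)$-module over the Robba ring, and an equivariant bundle on the Fargues--Fontaine curve. Call $D$ \emph{\'etale} if this bundle is trivial, and let $V(D)$ be its space of sections.
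\end{construction}

\begin{remark}\label{monomial}
Extensions of \'etale modules are \'etale. Suppose $D$ is a sum of rank one connections which Frobenius permutes cyclically. Then $D$ becomes \'etale after multiplying one Frobenius map in the cycle by a suitable scalar. Indeed, units of the Robba ring are bounded, so we can rescale the monomial Frobenius matrix until its nonzero entries have norm $1$.
\end{remark}

We say that $D$ has \emph{trivial monodromy} if $D[1/(x-1)]$ has a basis of horizontal sections. The Robba condition is then automatic.

\begin{lemma}\label{cris}
A representation is crystalline if and only if it is $V(D)$ for an \'etale $D$ with trivial monodromy.
\end{lemma}
\begin{proof}
The horizontal sections of such a $D$ form a $\varphi$-module $\Delta$ over $E$, and they are fixed by \eqref{taylor}. So the bundle of $D$ is a modification at $\infty$ of the bundle of $\Delta$. Hence $V(D)$ is crystalline \cite[Ch.\ 10]{FF18}. Conversely, for $\Delta=D_{\rm cris}(V)$ take $D=\sum_i(x-1)^{-i}\cO(U)\otimes\mathrm{Fil}^i\Delta$. Its bundle is the modification defined by the Hodge filtration, which is $V\otimes\cO$.
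\end{proof}

\begin{lemma}\label{cont}
Let $D_k$ and $D$ be Robba modules with bases, and let $D$ be \'etale. Suppose that the matrices of $(x-1)\theta$ converge on $U$, and that the Frobenius matrices converge on an open subannulus of $U_1$. Then $D_k$ is \'etale for $k\gg0$, and $V(D_k)\to V(D)$ in suitable bases.
\end{lemma}
\begin{proof}
Take a closed annulus where the Frobenius matrices converge. Let $J$ correspond to it, and let $I$ correspond to the smallest annulus containing it and its image under $\varphi$. The map $\varphi-1:\Bt^I\to\Bt^J$ is surjective with kernel $\Qp$, since it computes the cohomology of $\cO$ on the curve. Choose a continuous linear section.

Change all bases by the matrix of a basis of $V(D)$. The Frobenius matrices become $P_k\to1$. By contraction, the equation $(\varphi-1)z=(1-P_k)(1+\varphi z)$ has a solution $z_k\to0$. The columns of $1+z_k$ form a Frobenius invariant basis. The matrices of $g$ in these bases converge uniformly in $g$, by \eqref{taylor} and (F1).
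\end{proof}

\begin{theorem}\label{necessary}
A direct summand of a limit of crystalline representations is Robba.
\end{theorem}
\begin{proof}
We first note a uniqueness property. Let $X$ be a pro-analytic, $G_{K_\infty}$-invariant matrix over $\Bt^{[r,\infty)}\otimes E$. Suppose $X=P\varphi(X)P'$, where $P,P'$ are Laurent series in $u$. Then $X$ is a Laurent series in $u$. Indeed, on each closed annulus it is a Laurent series in some $u^{1/p^m}$ by \cite[Thm.\ 3.4.4]{GP21}. The equation removes the fractional powers near $|u|=1$, hence everywhere.

Let $V(D_k)\to V$, where the $D_k$ have trivial monodromy. Choose a reduced affinoid neighbourhood of $V$ in the framed deformation space. Karnataki--Poyeton \cite[Thm.\ A]{KP23} construct, inside the pro-analytic vectors, a locally free family of $(\varphi,\tau)$-modules over it. This family is defined on a fixed annulus near $|u|=1$ and commutes with specialization. By the uniqueness property, its fibre at $V(D_k)$ is $D_k$.

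Fix $m\gg0$. On $\varphi^{-m}(U)$ we thus have bases of $\varphi^{m*}D_k$ in which the period matrices and the matrices of $\varphi$ and $\nabla_\tau=t\theta$ converge. Let $M$ be the limit. It has simple poles, and satisfies the Robba condition by (F1).

On a circle without poles, $\zeta\in\mu_{p^m}$ acts on $\varphi^{m*}D_k$ by $\sum_l(\zeta-1)^l\binom\theta l$. By (F1) these descent data converge on such circles. By the maximum principle they converge everywhere. So $M$ descends, with its Frobenius and connection, to a Robba module $D$. Formula \eqref{taylor} also passes to the limit, and $V=V(D)$.

Finally, an idempotent of $V$ gives an idempotent of $D$ by the uniqueness property. It is horizontal because it commutes with $\nabla_\tau$.
\end{proof}

\section{Axiom: closing of cocycles}\label{s4}

A \emph{cocycle} is a matrix $R\in\GL_d(E(j))$. It is \emph{rationally equivalent} to $Z(j+1)^{-1}R(j)Z(j)$ for any invertible rational matrix $Z$. Put
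\[ R_n(j)=R(j+p^n-1)\cdots R(j+1)R(j). \]
At level $n$ we use the coordinate $w=j/p^n$.

\begin{axiom}\label{ax}
\begin{enumerate}
\item We have $R=(j-B)(j-A)^{-1}$ with $A,B$ constant. Let $a_i,b_i,s_i$ be the eigenvalues of $A$, $B$, $\Theta=B-A$. The numbers $0,a_i,b_i,s_i$ lie in $\Zp$ and are pairwise incongruent modulo $\Z$.
\item For each $n\ge0$ there are $t_i\in\Zp$ and an invertible analytic matrix $Y$ on $1<|w|<p$ such that $R_n=Y(w+1)\diag((1+1/w)^{-t_i})Y(w)^{-1}$.
\end{enumerate}
\end{axiom}

No uniformity in $n$ is assumed in (2).

\begin{theorem}\label{closing}
Assume Axiom \ref{ax}, with $d\ge2$ and $p\nmid d$. After a finite extension of $E$, there are matrices $Q_n\in\GL_d(E(j))$, for infinitely many $n$, with the following properties.
\begin{enumerate}
\item $Q_n(\infty)=1$, and $Q_n\to1$ for the Gauss norm on $|j|=1$. The poles of $Q_n^{\pm1}$ lie in $p^n\Zp$ and have bounded order.
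\item Each pole of $Q_n$ is $\lambda+N$ with $\lambda\in\{0,b_i\}$, $N\in\Z$ and $|N|_\infty=O(p^n)$. There is at most one pole for each $\lambda$. The same holds for $Q_n^{-1}$ with $\lambda\in\{0,a_i,s_i\}$.
\item $RQ_n$ is rationally equivalent to a diagonal cocycle with entries of the form $(j-\beta)/(j-\alpha)$.
\end{enumerate}
\end{theorem}

\subsection{Renormalization}
Assume $r=p^{1/2}\in|E^\times|$. Let $\DD_i$ be the disc $|j|\le rp^{-i}$, with Gauss norm $|\cdot|_i$. Since $E$ is locally compact, a bounded sequence of analytic functions has a subsequence converging on smaller domains. We pass to subsequences without comment.

\begin{lemma}\label{renorm}
There are $G_i\in\GL_d(\cO(\DD_i))$ such that $S_i=G_i(j+p^i)^{-1}R_iG_i$ satisfies $|S_i^{\pm1}|_i\le1$, and such that $|(G_i^{-1}G_{i+1})^{\pm1}|_{i+1}$ is bounded independently of $i$.
\end{lemma}
\begin{proof}
Let $H$ be the completion of $E(j)$ for $|\cdot|_i$, and put $\sigma_iv=R_i^{-1}v(j+p^i)$ on $H^d$. By Axiom \ref{ax}(2), all powers of $\sigma_i^{\pm1}$ are bounded, so $\sigma_i$ is pure of slope zero. The minimal monic twisted polynomial of any vector therefore has integral coefficients \cite[Ch.\ 14]{Ked10}. Hence
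\begin{equation}\label{CH}
\Lambda+\sigma_i\Lambda+\dots+\sigma_i^{d-1}\Lambda\quad\text{is stable under $\sigma_i^{\pm1}$, for every lattice $\Lambda\subset H^d$.}
\end{equation}
Every lattice has a basis in $\GL_d(\cO(\DD_i))$. Indeed, its intersection with $\cO(\DD_i)^d$ is a reflexive module over a ring $\cO_E\langle z\rangle$, hence is free. This gives $G_0$.

Suppose $G_i$ is chosen. Each of $S_i^{\pm1}$ becomes analytic on $\DD_i$ after multiplication by a monic polynomial of degree $d$ in $j/p^i$ with roots in $\Zp$. So $|S_i^{\pm1}|\le p^d$ on the boundary of each disc $lp^i+\DD_{i+1}$, $l\in\Z$. Thus $\sigma_{i+1}^{\pm1}$ is bounded in the basis $G_i$, independently of $i$. Apply \eqref{CH} to the lattice spanned by $G_i$.
\end{proof}

For a matrix function $q$, put $\|q\|_i=|G_i^{-1}qG_i|_i$. The next lemma supplies perturbations adapted to all these norms at once.

\begin{lemma}\label{levels}
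There are constants $e,K$ and, for infinitely many $n$, polynomial matrices $P_{n,1},\dots,P_{n,d^2}$ of degree $<e$ such that:
\begin{enumerate}
\item $\|P_{n,a}\|_{n-k}\le p^{Kk}$ for $0\le k\le n$;
\item the $G_n^{-1}P_{n,a}G_n$ converge on $|w|<r$, and their limits are linearly independent over the meromorphic functions.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\delta=d^2$ and $N=\delta e$. Let $\mathcal V$ be the $N$-dimensional space of polynomial matrices of degree $<e$. Let $p^{-v_i}$ be the norm of a fixed generator of $\det\mathcal V$ induced by $\|\cdot\|_i$. By Lemma \ref{renorm}, $\|\cdot\|_{i+1}\le p^c\|\cdot\|_i$ with $c$ independent of $i$ and $e$. So $\Delta_i=v_{i+1}-v_i+cN\ge0$.

Conjugation by $G_i$ has determinant $1$ on matrices modulo $j^e$. Projecting to these jets gives $v_i\le i\delta e^2/2+O(1)$. Hence
\begin{equation}\label{avg}
\sum_{i<n}\Delta_i\le\mu n+O(1),\qquad\mu=\delta e^2/2+cN.
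\end{equation}
Choose $e$ so large that $\mu'=N^2/(2\delta-2)-N-1$ exceeds $\mu$. By \eqref{avg}, the $n$ with $\Delta_n>\mu'$ have upper density at most $\mu/\mu'<1$. By the one-sided maximal inequality, the $n$ with $\Delta_{n-k}+\dots+\Delta_{n-1}>Kk$ for some $k$ have upper density at most $\mu/K$. For large $K$, infinitely many $n$ lie in neither set.

For such $n$, the norm $p^{ck}\|\cdot\|_{n-k}$ dominates $\|\cdot\|_n$ on $\mathcal V$, and the ratio of their determinants is at most $p^{Kk}$. So $\|\cdot\|_{n-k}\le p^{Kk}\|\cdot\|_n$.

Choose bases of $\mathcal V$ orthonormal for $\|\cdot\|_n$. Their conjugates by $G_n$ converge to $N$ functions bounded by $1$ on $|w|<r$. Since $\Delta_n\le\mu'$, the wedge product of these functions over $E$ has norm at least $p^{-\mu'}$ on $|w|=r/p$.

Suppose their rank over the meromorphic functions were at most $\delta-1$. Each order of vanishing at $0$ would then occur at most $\delta-1$ times in their $E$-span. The sum of the orders would be at least $\mu'+1$, so the wedge product would have norm at most $p^{-\mu'-1}$. This is a contradiction. We can therefore select the $P_{n,a}$ from the bases.
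\end{proof}

From now on $n$ runs through these levels. We may assume $S_n^{\pm1}\to S^{\pm1}$ on $1<|w|<r$. For a tuple of functions $f=(f_a)$, put
\[ \cH_nf=\sum_af_a\,G_n^{-1}P_{n,a}G_n,\qquad\cH=\lim\cH_n. \]
Fix a circle $|w|=\rho$, with $1<\rho<r$ and $\rho\in|E^\times|$, near which $\cH$ is invertible. Let $\sO$ be its ring of analytic functions. Let $\sO_{\le-m}$ consist of the series with all exponents at most $-m$.

For $f\in\sO_{\le-M}^{d^2}$ define
\[ Q^f=1+\sum_af_aP_{n,a},\qquad
\hat S_i^f=G_i(j+p^i)^{-1}(RQ^f)(j+p^i-1)\cdots(RQ^f)(j+1)\,R(j)G_i(j). \]
The factor $Q^f(j)$ is omitted from this product, so $\hat S^f_i$ is meromorphic on $\DD_i$ for $i\le n$.

\begin{lemma}\label{tail}
For large $M$, the map $f\mapsto\hat S_n^f\in M_d(\sO)$ is Lipschitz on $|f|\le1$ with constant $O((\rho/p)^M)$, uniformly in $n$. Moreover $Q^f\to1$ on $|j|=1$ as $n\to\infty$.
\end{lemma}
\begin{proof}
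Let $i=n-k$ with $k\ge1$. On $|j|=p^{-i}$, Lemma \ref{levels} gives
\[ |G_i^{-1}(Q^f-Q^{f'})G_i|\le\eta_i:=p^{Kk}(\rho/p^k)^M|f-f'|. \]
The case $i=0$ proves the last assertion.

Up to a bounded change of basis, $\hat S^f_{i+1}$ is a product of $p$ translates of $\hat S_i^f$ and $p-1$ translates of $G_i^{-1}Q^fG_i$. The latter are evaluated on $|j|=p^{-i}$. So $\epsilon_i=|\hat S^f_i-\hat S_i^{f'}|_i$ satisfies $\epsilon_0=0$ and $\epsilon_{i+1}\le c\max(\epsilon_i,\eta_i)$, as long as the factors stay within distance $1$ of their values at $f=0$. For large $M$ this holds by induction, taking $f'=0$ first. We get $\epsilon_n=O((\rho/p)^M)|f-f'|$. Clearing the $d$ poles transfers the estimate to $|w|=\rho$.
\end{proof}

\subsection{Almost reducibility}
We shall make choices depending on an integer $\nu\to\infty$, including a scale $\ell=\ell_\nu\to\infty$. A quantity is \emph{moderate} if it is at most $p^{c\ell}$ for some $c$ independent of $\nu$. It is \emph{negligible} if, for every $c$, it is at most $p^{-c\ell}$ for large $\nu$. In the end $\nu$ will be fixed, so we may enlarge $E$ depending on $\nu$.

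\begin{lemma}\label{reduce}
On a fixed annulus around $|w|=\rho$ there are a gauge $Y$ and a constant matrix $C$ with eigenvalues in $\Zp$, such that:
\begin{enumerate}
\item $Y^{\pm1}$, $C$, and $(m+\ad C)^{-1}$ for $0<|m|_\infty\le\nu\ell$, are moderate;
\item $Y(w+1)^{-1}SY-(1+1/w)^{-C}$ is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Step 1} (a connection). Put $\sigma_nv=S_n^{-1}v(w+1)$. Work on a circle in $1<|w|<r$ with radius in $|E^\times|$. By Axiom \ref{ax}(2), $\sigma_n-1$ is topologically nilpotent, and $\log\sigma_n$ is a connection isomorphic to $\bigoplus(d/dw+t_i/w)$.

As in \eqref{CH}, $\sigma_n$ preserves a lattice at bounded distance from the standard one. Its reduction is linear, since $|w|>1$, and it is unipotent. So $(\sigma_n-1)^d$ is divisible by a uniformizer on this lattice. The series $\log\sigma_n$ thus converges uniformly in $n$.

By (F1), $\nabla=\lim\log\sigma_n$ is a connection satisfying the Robba condition. With $\vartheta=w\nabla$ we have
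\begin{equation}\label{exp}
S^{-1}v(w+1)=\sum_{m\ge0}w^{-m}\tbinom\vartheta mv.
\end{equation}

\textbf{Step 2} (a nearly constant matrix). Choose $k$ with $2k\nu^{d^2}<p^k$, and apply (F2) to $\vartheta$. The zeros of the determinant are stable under $\mu_{p^k}$, while the logarithm of its norm lies between $0$ and $O(k)$. So it has no zeros on a smaller annulus. There the $e_a$ form a basis, with inverse of norm $p^{O(k)}$. The $(a,b)$ entry of $\vartheta$ only involves exponents congruent to $t_b-t_a$ modulo $p^k$.

Let $d_{ab}$ be the archimedean distance from $t_a-t_b$ to $p^k\Z$. For some $\ell=k\nu^i$ with $0\le i<d^2$, no $d_{ab}$ lies in $(\ell,\nu\ell]$. Then $d_{ab}\le\ell$ is an equivalence relation. Multiply the $e_a$ by powers $w^m$ with $|m|_\infty\le\ell$, so that each $t_a$ becomes that of a representative of its class. All nonconstant terms of the matrix now have exponents larger than $\nu\ell$ in absolute value. On a smaller annulus the matrix is $C+O(p^{-c\nu\ell})$, with $c>0$ and $C$ moderate and block diagonal.

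\textbf{Step 3} (the eigenvalues). Let $\lambda$ be an eigenvalue of the block of $t_a$, at distance $\epsilon>0$ from $t_a+p^k\Zp$. On the image of $1_{t_a+p^k\Zp}(\vartheta)$, the inverse of $\vartheta-\lambda$ has norm at most $\max(p^k,\epsilon^{-1})^{O(1)}$. Applying this to an eigenvector gives $\epsilon\le p^{-c'\nu\ell}$.

Triangularize each block by an integral matrix, and move its diagonal entries into $t_a+p^k\Zp$. For $0<|m|_\infty\le\nu\ell$, the eigenvalues of $m+\ad C$ are now nonzero modulo $p^k$. This proves (1).

For (2), compare \eqref{exp} with the same series for $w\,d/dw+C$. The terms with $m>\sqrt\nu\,\ell$ are negligible. The other terms differ negligibly, since the powers of both operators are moderate and $|m!|^{-1}\le p^m$.
\end{proof}

\subsection{Proof of Theorem \ref{closing}}

\textbf{Step 1} (an approximate solution). For $t\in\mathbb N$ put $\pi_t=\prod_{l=0}^{t-1}(1+l/w)$. The coefficient of $w^{-m}$ in $\pi_t^{\pm1}$ is an integer valued polynomial in $t$ of degree at most $2m$. Thus $\pi=\pi_{-C}$ is defined, and $\pi^{\pm1}$ is moderate on $|w|\ge\rho'$ for any fixed $\rho'>1$. We have
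\[ T:=1-C/w=\pi(w+1)(1+1/w)^{-C}\pi(w)^{-1}. \]

A unit of $\sO$ is the product of a power of $w$, a unit on $|w|\le\rho$, and a unit of $1+\sO_{\le-1}$ at distance less than $1$ from $1$. As $p\nmid d$, the last factor of $\det(Y\pi^{-1})$ is a $d$-th power $\chi^d$. The ring $\sO$ is Euclidean, so $\SL_d(E[w^{\pm1}])$ is dense in $\SL_d(\sO)$.

We can therefore approximate $\chi^{-1}Y\pi^{-1}$, up to a negligible error, by a matrix $Y_0$ such that $Y_0^{\pm1}$ are meromorphic on $|w|\le\rho$ with poles only at $0$. Put $\kappa_0=\chi(w)/\chi(w+1)\in1+\sO_{\le-2}$. Then $\kappa_0Y_0(w+1)^{-1}SY_0-T$ is negligible.

\textbf{Step 2} (an exact solution). Put $M=\lfloor\nu\ell/3\rfloor$. The unknowns are
\[ y\in\mathfrak{sl}_d\otimes\langle w^{-1},\dots,w^{-3M}\rangle,\qquad f\in\sO_{\le-M}^{d^2},\qquad h\in\sO_{\le-2}. \]
Write $y=\sum y_lN_l$ in a basis of $\mathfrak{sl}_d$ consisting of square zero matrices. Put $Y_y=Y_0\prod_l(1+y_lN_l)$, $\kappa=\kappa_0(1+h)$, and
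\begin{equation}\label{X}
X=\kappa\,Y_y(w+1)^{-1}\,\hat S_n^f\,(1+\cH_nf)\,Y_y(w).
\end{equation}
Let $\Pi$ be the projection onto $M_d(\sO_{\le-2})$. We solve $\Pi X=0$.

Take $n$ large in terms of $\nu$. The value of $\Pi X$ at the origin is negligible. On a ball of negligible radius, Lemma \ref{tail} shows that $\Pi X$ differs by a map with negligible Lipschitz constant from
\[ \mathcal L(y,f,h)=\Pi\big(hT+Ty(w)-y(w+1)T+T\cH'f\big),\qquad\cH'f=\pi Y^{-1}(\cH f)Y\pi^{-1}. \]
It suffices to give $\mathcal L$ a moderate right inverse up to negligible error. We use the following observation. Since $M/\ell\to\infty$, a function which is moderate on a fixed annulus around our circle has negligible terms beyond the exponents $\pm M$.

Let $g\in M_d(\sO_{\le-2})$ have norm $1$. If its exponents are all at most $-2M$, take for $f$ the part of $\cH'^{-1}(T^{-1}g)$ in $\sO_{\le-M}$.

Suppose instead that its exponents lie in $[-2M,-2]$. Take $h=\mathrm{tr}(T^{-1}g)/d$. Put $g'=\pi^{-1}(T^{-1}g-h)\pi$ and $\nabla'=d/dw+\ad C/w$. With $y=\pi y'\pi^{-1}$, the remaining equation is $(1-e^{\nabla'})y'=g'$. The matrix $g'$ is traceless, has exponents at most $-2$, and is negligible below the exponent $-3M$. After truncation it has a moderate primitive $\nabla'^{-1}g'$, by Lemma \ref{reduce}(1). Take
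\[ y'=-\sum_{m\ge0}B_m\frac{\nabla'^m}{m!}\,\nabla'^{-1}g', \]
where the $B_m$ are the Bernoulli numbers. Here $|B_m|\le p$ and $\nabla'^m/m!=w^{-m}\binom{w\nabla'}m$. So the series converges, is moderate, and again has negligible terms below $-3M$. Truncating $y$ gives the required inverse.

Now fix a large $\nu$. By contraction, $\Pi X=0$ has a solution for all large $n$, with $|T^{-1}X-1|<1$, $|\cH_nf|<1$ and $|h|<1$. Thus $wX$ is analytic on the disc $\DD=\{|w|\le\rho\}$, and its determinant has $d$ zeros there.

\textbf{Step 3} (rationality). Put $Q=\kappa Q^f$. It is analytic on $|w|\ge\rho$, and it is $1+O(j^{-2})$ at infinity because $M>e$. It is invertible there, since $|\det Q-1|<1$. By \eqref{X}, on the circle
\[ G_n^{-1}QG_n=(\hat S^f_n)^{-1}\,Y_y(w+1)\,X\,Y_y(w)^{-1}. \]
The right side is meromorphic on $\DD$. Hence $Q$ is rational, and $Q^{\pm1}$ have poles of order bounded independently of $n$.

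Apart from $0$ and $-p^n$, the poles of $Q$ are among the points $b_i-l\in p^n\Zp$ with $0\le l<p^n$. Those of $Q^{-1}$ are among the analogous points $a_i-l$ and the zeros of $\det(wX)$. By Lemma \ref{tail}, $Q\to1$ on $|j|=1$.

\textbf{Step 4} (diagonalization). Put $\cR=RQ$ and $Z=G_nY_y$. On $\DD$ we have $\cR_n=\upsilon Z(w+1)XZ(w)^{-1}$, where $\upsilon=\prod_{0<l<p^n}\kappa(j+l)$ is a unit.

Define a lattice at each finite point as follows. On $\DD$, take the lattice spanned by $Z$. On $\DD+l$ for $0<l<p^n$, take its transport by $\cR$. Elsewhere take the standard lattice. Let $\Lambda$ be the $E[j]$-module of rational vectors lying in all these lattices. It differs from $E[j]^d$ at $O(p^n)$ points, by a bounded amount at each.

Put $(\mathsf tv)(j)=\cR(j-1)v(j-1)$. This operator is an isomorphism on the lattices except when it arrives in $\DD$, where it is given by $\upsilon X(w-1)$. So $(j-p^n)(\mathsf t-1)$ preserves $\Lambda$. It also preserves the filtration of $\Lambda$ by degree at infinity, whose steps are finite dimensional. On the graded piece of degree $m$ it acts by $-\Theta-m$.

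The numbers $s_i+m$ are all distinct. For each $i$, choose an eigenvector $v_i$ with eigenvalue $-s_i-m_i$, where $m_i$ is minimal. Their leading terms generate the associated graded module, so the $v_i$ form a basis of $\Lambda$. Moreover $|m_i|_\infty=O(p^n)$, and
\[ \mathsf tv_i=\frac{j-p^n-s_i-m_i}{j-p^n}\,v_i. \]
This proves (3) for $Q$. Taking determinants shows that the zeros of $\det(wX)$ are the points $j=s_i+m_i$.

Finally put $Q_n=(j/(j+p^n))^NQ$ for a large fixed $N$. This removes the pole of $Q$ at $0$ and the pole of $Q^{-1}$ at $-p^n$. The scalar factor is rationally equivalent to $1$, and it tends to $1$ on $|j|=1$. So (1)--(3) hold. \qed

\section{Verification: Mellin transform}\label{s5}

A series $\sum y_jx^j$ solves $[A,B]$ exactly when $(j+1-A)y_{j+1}=(j-B)y_j$. For $v_j=(j-A)y_j$, this is the recurrence with cocycle
\[ R=(j-B)(j-A)^{-1}=1-\Theta(j-A)^{-1}. \]

\begin{prop}\label{verify}
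Suppose that $[A,B]$ satisfies the Robba condition on $|x|=1$, and that $0,a_i,b_i,s_i$ have pairwise Diophantine differences. Then Axiom \ref{ax} holds.
\end{prop}
\begin{proof}
For $s=s_i$, let $\sum_mc_m(1-x)^{s+m}$ be a solution at $x=1$ with $c_0\ne0$. By (F4), $|c_m|\eta^m\to0$ for all $\eta<1$. Put
\[ Y_i(j)=(1-A/j)\sum_{m\ge0}c_m\prod_{l=1}^m\frac{-s-l}{j-s-l}. \]
The numerator of the product has norm at most $|m!|$. Suppose $j$ has distance at least $p^{-k}$ from $\Zp$. Then any $p^k$ consecutive denominators have product of norm at least $|(p^k)!|$. So the product decays exponentially in $m$, and $Y=(Y_i)$ is analytic on $\mathbb P^1\setminus\Zp$.

The product is the ratio of the coefficients of $x^j$ in $(1-x)^{s+m}$ and $(1-x)^s$. The differential equation therefore gives, term by term,
\[ R(j)Y(j)=Y(j+1)\diag(1-s_i/j). \]
The matrix $Y(\infty)$ is invertible. The zeros of $\det Y$ form a discrete set stable under $\Z$, so there are none.

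It remains to treat the cocycle $1-s/j$. For $s\in\mathbb N$ it equals $\gamma(j+1)/\gamma(j)$, with $\gamma=\prod_{l=1}^s(j-l)^{-1}$. On $1<|w|<p$, this $\gamma$ is a constant times $w^{-t}\eta$. Here $t=\lfloor s/p^n\rfloor$, and $\eta$ is a Laurent series over $\Qp$ with $|\eta-1|<1$. So the product over $p^n$ steps is $(1+1/w)^{-t}\eta(w+1)/\eta(w)$. For general $s\in\Zp$, approximate $s$ by positive integers and take a convergent subsequence of $(t,\eta,\eta^{-1})$.
\end{proof}

\begin{prop}\label{triang}
Assume in addition that $d\ge2$ and $p\nmid d$. For infinitely many $n$ there are systems $[A_n,B_n]$ of a fixed rank such that:
\begin{enumerate}
\item $A_n\to A\oplus0$ and $B_n\to B\oplus0$;
\item the eigenvalues of $A_n$ are the $a_i$ and the poles of $Q_n$, and those of $B_n$ are the $b_i$ and the poles of $Q_n^{-1}$;
\item a gauge over $E[x^{\pm1}]$ makes $[A_n,B_n]$ upper triangular, with diagonal entries $[\alpha_l,\beta_l]$ for some $\alpha_l,\beta_l\in\Zp$.
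\end{enumerate}
\end{prop}
\begin{proof}
The companion matrix of a common denominator gives a realization $Q_n=1-F(j-A')^{-1}F'$ of bounded size, with $A'$ and $F'$ integral and $F\to0$. Pass to the minimal realization, using the induced lattice. Then the eigenvalues of $A'$ and $A'+F'F$ are the poles of $Q_n$ and $Q_n^{-1}$ \cite{BGK79}. They tend to $0$. So after triangularizing $A'$ integrally and rescaling the basis slowly with $n$, we have $A',F,F'\to0$. Put
\[ A_n=\begin{pmatrix}A&-F\\0&A'\end{pmatrix},\qquad
B_n=A_n+\begin{pmatrix}1\\F'\end{pmatrix}\begin{pmatrix}\Theta&F\end{pmatrix}
=\begin{pmatrix}B&0\\F'\Theta&A'+F'F\end{pmatrix}. \]
This gives (1) and (2). The cocycle of $[A_n,B_n]$ preserves the image of $\binom1{F'}$. It acts there by $RQ_n$, and it acts trivially on the quotient.

Let $\mathscr D=\overline E[\theta]\langle x^{\pm1}\rangle$. Let $\mathscr M$ be the holonomic module presented by $(\theta-A_n)-x(\theta-B_n)$. Inverting the nonzero polynomials in $\theta$ is exact, and turns $\mathscr M$ into the difference module of the recurrence. By Thm.\ \ref{closing}(3), its composition factors are those attached to systems $[\alpha,\beta]$ of rank one.

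A simple $\mathscr D$-module killed by this localization is $\mathscr D/\mathscr D(\theta-\alpha)$ for some $\alpha$. Two simple modules with the same nonzero localization meet inside it, and so are isomorphic. Hence every composition factor of $\mathscr M$ has generic rank at most one.

The connection thus has a full flag. Its graded pieces are regular with exponents in $\Zp$, so the flag can be chosen over $E$. Saturating it over $E[x^{\pm1}]$ gives (3).
\end{proof}

\section{Approximation by crystalline representations}\label{s6}

\subsection{The main theorem}

\begin{theorem}\label{sufficient}
Let $D$ be a generic \'etale Robba module. After a finite extension of $E$, there is a representation $V'$ such that $V(D)\oplus V'$ is a limit of crystalline representations over $E$.
\end{theorem}

\begin{proof}
\textbf{Step 1} (a Fuchsian model). By (F3), $D$ has a normal gauge $W_0$ on $U_0$ with constant matrix $\diag(a_i)$. Frobenius transports it to a normal gauge $W_1$ on $U_1$ with constant matrix $\diag(pa_i)$. The Frobenius matrix is $W_1\varphi(W_0)^{-1}$.

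These gauges extend $D$ to a logarithmic connection on $\mathbb P^1$. By Plemelj's argument \cite[\S18]{IY08}, the underlying bundle becomes trivial after multiplying the basis vectors at $\infty$ by suitable powers of $x$. So the connection of $D$ is a system $[A,B]$ with $b_i\in pa_i+\Z$.

Add at most two rank one systems $[\alpha,\beta]$, so that the rank is at least $2$ and prime to $p$. Almost all $\alpha,\beta\in p\Zp$ preserve the Diophantine hypothesis. Prop.\ \ref{triang} then gives
\[ \cA_n=[A_n,B_n]\longrightarrow\cA=[A,B]\oplus[A^0,B^0], \]
with $A^0,B^0$ diagonal over $p\Zp$.

Fix a relatively compact open annulus in $U_1$, and its image in $U_0$. Convergence of gauges below refers to these two annuli. By Thm.\ \ref{closing}(2), no two eigenvalues of $A_n$ differ by a nonzero integer, and likewise for $B_n$. Lemma \ref{dio} applies to their differences. So Lemma \ref{nf}(1), used at $0$ and at $\infty$, gives normal gauges for $\cA_n$ converging to those for $\cA$. On $U_1$ we shift the simple eigenvalue $b_i$ back to $pa_i$ by a power of $x$.

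\textbf{Step 2} (Jordan blocks). The next perturbation will not preserve the relation between the exponents $a_i$ and $pa_i$. We enlarge the system to make room for this. Choose $c\in p\Zp$ such that $c$ and $c/p$ have Diophantine difference with all exponents used so far. Put
\[ \cB_n=\begin{pmatrix}\cA_n&\omega\\0&\mathcal F\end{pmatrix},\qquad
\mathcal F=\bigoplus_{i=1}^d\big([a_i,c]\oplus[c/p,pa_i]\big),\qquad\cB=\lim\cB_n. \]
Here $\omega$ is a fixed Laurent polynomial matrix supported in the rows of $D$, chosen as follows. In the normal gauges on $U_0$, the entry joining the two exponents $a_i$ has nonzero constant term. In the normal gauges on $U_1$, the same holds for the two exponents $pa_i$. These conditions concern different columns of $\omega$, so they can all be met.

We remove the nonconstant terms of the upper right block, using Lemma \ref{dio}. This gives normal gauges for $\cB_n$ converging to normal gauges for $\cB$. Put $J_i=\left(\begin{smallmatrix}a_i&1\\0&a_i\end{smallmatrix}\right)$. After a constant change of basis fixing the vectors of $D$, the constant matrices of $\cB$ on $U_0$ and $U_1$ are
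\begin{equation}\label{blocks}
\bigoplus_iJ_i\oplus(c/p)1_d\oplus A^0,\qquad\bigoplus_ipJ_i\oplus c1_d\oplus B^0.
\end{equation}

\textbf{Step 3} (trivial monodromy). Fix $n$, and triangularize $\cA_n$ with diagonal $[\alpha_l,\beta_l]$, $1\le l\le h$. Choose integers $\alpha_{l,k},\beta_{l,k},c_k$ of size $O(p^k)$, congruent to $\alpha_l,\beta_l,c$ modulo $p^k$, such that
\[ \alpha_{1,k}<\dots<\alpha_{h,k}<c_k/p<\beta_{h,k}/p<\dots<\beta_{1,k}/p, \]
with all gaps at least $p^k$. For each $i$ there are unique $l,l'$ with $\alpha_l\equiv a_i$ and $\beta_{l'}\equiv pa_i$ modulo $\Z$. Define integers
\[ a_{i,k}=\alpha_{l,k}+a_i-\alpha_l,\qquad b_{i,k}=\beta_{l',k}+pa_i-\beta_{l'}. \]
Define $\cB_{n,k}$ by changing only the diagonal of $\cB_n$. Replace $[\alpha_l,\beta_l]$ by $[\alpha_{l,k},\beta_{l,k}]$, and replace $\mathcal F$ by
\[ \bigoplus_i\big([b_{i,k}/p,\,c_k]\oplus[c_k/p,\,pa_{i,k}]\big). \]

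For large $k$ this system has a rational fundamental matrix. Indeed, the diagonal solutions $x^\alpha(1-x)^{\beta-\alpha}$ are rational. After dividing by them, the system is solved by iterated integrals. The chosen inequalities make every integrand regular at $0$ and $\infty$. Its only possible pole is at $1$, so its residue vanishes and its primitive is rational.

Make the diagonal constant using powers of $1-x$ on $U_0$ and powers of $1-1/x$ on $U_1$. Lemma \ref{nf}(2) then gives normal gauges for $\cB_{n,k}$ converging to those for $\cB_n$. Taking $k$ large in terms of $n$, we obtain systems $\cB'_n\to\cB$ with trivial monodromy and convergent normal gauges.

\textbf{Step 4} (Frobenius). The constant matrices of $\cB_n'$ are diagonalizable with integer eigenvalues. A change of basis tending to $1$ splits them according to the distinct eigenvalues in \eqref{blocks}.

The block near $J_i$ has eigenvalues $a_{i,k}$ and $b_{i,k}/p$. The block near $pJ_i$ has eigenvalues $b_{i,k}$ and $pa_{i,k}$. So the second block and $p$ times the first have the same characteristic polynomial. Since $J_i$ has a cyclic vector, they are conjugate by a matrix tending to $1$. The middle blocks are the scalars $c_k/p$ and $c_k$.

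Call the last blocks $A_n^0$ and $B^0_n$, and form
\[ \cB'_n\oplus[B_n^0/p,\,0]\oplus[0,\,pA_n^0]. \]
The new summands have trivial monodromy. They have convergent normal gauges, given by matrix powers of $1-x$ and $1-1/x$. The remaining blocks are now $A_n^0,\ B_n^0/p,\ 0$ on $U_0$, and $B_n^0,\ 0,\ pA_n^0$ on $U_1$.

A fixed permutation of blocks therefore identifies $p$ times the constant matrix on $U_0$ with the constant matrix on $U_1$. This defines a horizontal Frobenius. It extends to all of $U_1$, since it is determined by a linear map on the rational solutions. We obtain Robba modules $D_n$ with trivial monodromy, converging to a Robba module $D^\sharp$.

By construction, $D$ with its given Frobenius is a submodule of $D^\sharp$. The quotient is a sum of cycles of rank one connections, of lengths $2$ and $3$. On each cycle we may multiply one Frobenius map by a scalar independent of $n$, using the block of $c_k/p$ or a block of $A_n^0$. The cycles belonging to the eigenvalue $0$ of $A^0$ are already \'etale. By Rem.\ \ref{monomial}, we can thus make $D^\sharp$ \'etale.

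By Lemmas \ref{cont} and \ref{cris}, $V(D^\sharp)$ is a limit of crystalline representations. The representation $V(D)\oplus V(D^\sharp/D)$ is a limit of conjugates of $V(D^\sharp)$, so it is such a limit too.
\end{proof}

\subsection{Final remarks}

\begin{remark}
The last argument shows that a subquotient of a limit of crystalline representations is also a direct summand of such a limit. Since limits are stable under sums, duals and tensor products, their direct summands form a Tannakian category. Thm.\ \ref{main} places this category inside the category of Robba representations, and shows that it contains every generic object.
\end{remark}

\begin{remark}
Theorem \ref{main}(2) has two restrictions which we have not removed.
\begin{enumerate}
\item Genericity excludes Liouville exponents and integral Sen weights. It is used for the Fuchsian model, for Prop.\ \ref{verify}, and for the normal forms in \S\ref{s6}. No condition is imposed on the accessory parameters or on the logarithmic growth of solutions.
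\item The summand $V'$ is essential to the method, since the zeros and poles of $Q_n$ become its exponents. We do not prove that one can take $V'=0$.
\end{enumerate}
\end{remark}

\end{document}
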